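\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gB}{\mathfrak{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
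\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\YD}{{}^{H}_{H}\mathcal{YD}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\FP}{FPdim}

\begin{document}

\title[Dual Chevalley property and cocycle deformation]{Construction of all finite-dimensional Hopf algebras with the dual Chevalley property by cocycle deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero, every finite-dimensional Hopf algebra whose coradical is a Hopf subalgebra is a cocycle deformation of a bosonized Nichols algebra.
The coradical may be any semisimple Hopf algebra.
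We prove the analogous result for finite tensor categories with the Chevalley property.
Both follow from a parity theorem for the homology of finite Nichols algebras in braided fusion categories.
We obtain it from Hodge theory, without using any classification or any list of defining relations.
\end{abstract}

\maketitle

\section*{Introduction}

The lifting method \cite{AS1} for classifying Hopf algebras meets two difficulties.
Let $A$ be a finite-dimensional Hopf algebra with the {\em dual Chevalley property}, which means that its coradical $H$ is a Hopf subalgebra.
Then $\gr A$ is the bosonization $R\#H$ of a graded braided Hopf algebra $R$ in $\YD$, and $R$ includes the Nichols algebra $\gB(V)$ of $V=R(1)$.
One has to determine $R$, and then to recover $A$ from $\gr A$.
Both steps are usually carried out on long lists of relations.
Masuoka \cite{M3} showed, for the quantized enveloping algebras and their analogues, that cocycle deformation \cite{D} can replace much of this work.
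How far this goes depends on two questions.
\begin{enumerate}
\item[(G)] Is $R=\gB(V)$? Dually, is every finite-dimensional pre-Nichols algebra in $\YD$ a Nichols algebra?
\item[(C)] Is $A$ a cocycle deformation of $\gr A$?
\end{enumerate}
For pointed $A$, (G) is the Andruskiewitsch--Schneider conjecture \cite{AS1}.
Question (C) underlies the lifting strategy of \cite{AAGMV}.
Our main theorem, Theorem \ref{5.2}, answers both in characteristic zero for {\em every} $H$: there is a $2$-cocycle $\sigma$ such that
\[ A\simeq(\gB(V)\#H)^{\sigma}. \]

For group algebras $H$ of abelian groups, (G) was proved by Angiono \cite{An}, after \cite{AS2}, and (C) by Angiono and Garc\'{\i}a Iglesias \cite{AG}, after \cite{M2}.
For classes of non-abelian groups, see \cite{ALS}, \cite{AHV}, \cite{AGu}, and for classes of tensor categories, see \cite{AGa}, \cite{Li}.
These works rest on a classification of the Nichols algebras involved.
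No such classification is available for a general $H$; the semisimple Hopf algebras themselves are not classified.
In that generality, Angiono, Ardizzoni and Menini \cite{AAM}, Angiono, Kochetov and Mastnak \cite{AKM}, and Meir \cite{Me} reduced the questions to statements of cohomological vanishing or rigidity.
We prove those statements.
They are special cases of the following {\em parity theorem} (Theorem \ref{4.7}).
\begin{quote}
{\it Let $B$ be a finite Nichols algebra in a braided fusion category over $\C$.
Then $\Tor^{B}_{i}(\one,\one)$ and $\Tor^{B}_{j}(\one,\one)$ have no simple summand in common when $i-j$ is odd.}
\end{quote}

In Section 1 we describe graded Yetter-Drinfeld modules over $B$ as factorizable perverse sheaves.
This is deduced from a theorem of Kapranov and Schechtman \cite{KS}, who suggested such a description; for small quantum groups it is due to Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}.

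Section 2 contains the observation from which parity comes.
The trace of a symmetric algebra does not distinguish $\varphi^{\dagger}\varphi$ from $\varphi\varphi^{\dagger}$, while the Hodge-Riemann relations give them opposite signs when $\varphi$ has odd weight.

Section 3 supplies the Hodge theory.
We start from Godfard's Hodge structures on braided fusion categories \cite{G1}, \cite{G2}, and polarize them compatibly with gluing.
For unitary categories this step, and hence those two preprints, are not needed.

In Section 4 we construct the projective Yetter-Drinfeld modules as nearby cycles, and prove the parity theorem.
Their endomorphism algebras are symmetric because $B$ is finite.
Fusion by nearby cycles is taken from \cite{BFS}, and the use of monodromy and weights in representation theory goes back to \cite{BB}, \cite{BGS}.
Weights appear in the setting of \cite{KS} also in \cite{Ma}.

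In Section 5 we deduce the main theorem.
We also show that every finite tensor category with the Chevalley property is the category of comodules over a Nichols algebra (Theorem \ref{5.4}).
This proves in particular that pointed finite tensor categories are generated by objects of length at most $2$, as conjectured in \cite[Section 5.11]{EGNO}.
Section 6 gives examples. \vspace{7pt}

\noindent
\textbf{Notation.} The ground field is $\C$, unless stated otherwise.
$\cC$ denotes a braided fusion category, $\one$ its unit, and $\Lambda$ a set of representatives of its simple objects; see \cite{EGNO}.
A graded object $M=\bigoplus M(n)$ is {\em finite} if almost all $M(n)$ vanish.
We write $M\langle a\rangle$ for $M$ with degrees raised by $a$, and $\ch M=\sum\FP M(n)\,t^{n}$.
A {\em pre-Nichols algebra} of $V\in\cC$ is a graded bialgebra with $R(0)=\one$, generated by $R(1)=V$ \cite{M3}.
It is the Nichols algebra $\gB(V)$ if $V$ is its object $P(R)$ of primitives.
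For $p\in\Q$ we write $(-1)^{p}=\exp(\pi\sqrt{-1}\,p)$.

\section{Preliminaries on Yetter-Drinfeld modules and factorizable sheaves}

Until the end of Section 4, $B=\gB(V)=TV/I$ is a finite Nichols algebra in $\cC$, with top degree $n_{B}$.
For a graded left $B$-module, respectively comodule, $M$ which is bounded below, set
\[ H_{i}(M)=\Tor^{B}_{i}(\one,M),\qquad H^{i}(M)=\Cotor_{B}^{i}(\one,M). \]
These are graded objects of $\cC$.
$M$ is free if and only if $H_{1}(M)=0$, and cofree if and only if $H^{1}(M)=0$.
We have
\begin{equation}\label{eq1.1}
H_{0}(\one)=\one,\qquad H_{1}(\one)=V,\qquad H_{2}(\one)=I/(VI+IV),
\end{equation}
\begin{equation}\label{eq1.2}
\ch M=\ch B\cdot\textstyle\sum_{i}(-1)^{i}\ch H_{i}(M).
\end{equation}

Let $\cO$ be the rigid braided category of finite $\Z$-graded left Yetter-Drinfeld modules over $B$ in $\cC$.
An object $Y\in\cC$ placed in a single degree gives rise to the induced object $\Delta(Y)$ and the coinduced object $\nabla(Y)$ of $\cO$.
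The former is the free module $B\otimes Y$, the latter is the cofree comodule $B\otimes Y$, and
\begin{equation}\label{eq1.3}
\begin{aligned}
\Hom_{\cO}(\Delta(Y),M)&=\Hom(Y,H^{0}(M)),\\
\Hom_{\cO}(M,\nabla(Y))&=\Hom(H_{0}(M),Y).
\end{aligned}
\end{equation}
In particular, $\End\nabla(Y)=\C$ if $Y$ is simple.
If $M\in\cO$ is free, with lowest component $Y$, then $\Delta(Y)$ embeds in $M$ with free quotient.

A finite-dimensional algebra is {\em symmetric} if it has a linear form $\tau$ such that $(a,b)\mapsto\tau(ab)$ is symmetric and non-degenerate.

\begin{lemma}\label{1.1}
Suppose that $\cC$ is non-degenerate.

(1) $\cO$ has enough projectives, and they are the objects which are both free and cofree.
They are injective, and their endomorphism algebras are symmetric.

(2) Let $P,P'$ be projectives whose lowest components are isomorphic and have the same degree.
If $P$ is indecomposable, it is a direct summand of $P'$.
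\end{lemma}
\begin{proof}
(1) Record the degree modulo $s$ in the subcategory $\mathrm{Vec}_{\Z/s}$, with trivial braiding, of the center $Z(\mathrm{Vec}_{\Z/s})$.
Let $\cO_{s}$ be the category of Yetter-Drinfeld modules over $B$ in $\cC\boxtimes Z(\mathrm{Vec}_{\Z/s})$.
It is a factorizable finite tensor category \cite{Sh}, hence unimodular \cite[Proposition 8.10.10]{EGNO}.
Since it is braided, its double dual is isomorphic to the identity as a linear functor.
By \cite[Theorem 4.14]{FSS}, it is the module category of a symmetric algebra.

Let $M\in\cO$ be free and cofree.
In $\cO_{s}$, adjunction identifies $\Hom(\Delta(Y)\otimes M,-)$ with the functor of colinear maps out of $Y\otimes M$.
This functor is exact, because injective comodules over a finite Hopf algebra are projective.
As $M$ is filtered by objects $\Delta(Y)$, we see that $M\otimes M$ is projective in $\cO_{s}$.
So is $M$, which is a retract of $M\otimes M\otimes M^{*}$.
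The exact functor $\cO\to\cO_{s}$ is fully faithful on any given finite set of objects, once $s$ is large.
Hence $M$ is projective and injective in $\cO$, and $\End M$ is symmetric.

The free and cofree objects form a tensor ideal closed under direct summands.
It contains $P_{0}=\Delta(\one)\otimes\nabla(\one)$, and every $M$ is a quotient of $P_{0}^{*}\otimes P_{0}\otimes M$.
This proves the rest.

(2) Both objects include the same $\Delta(Y)$.
By injectivity there are maps $P\to P'\to P$ which are the identity on it.
The composite is not nilpotent, and so is invertible.
\end{proof}

Let $\Sym^{n}$ be the space of effective divisors $D$ of degree $n$ on $\C$.
We identify $D$ with a monic polynomial, and call $n[0]$ the {\em origin}.
A $\cC$-valued perverse sheaf is a family of ordinary ones, indexed by $\Lambda$.
The braiding makes $X_{1}\otimes\dotsb\otimes X_{n}$ into a $\cC$-valued local system on the space of $n$ distinct points of $\C$, with $X_{i}$ placed at the $i$th point.
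Let $\cI_{n}$ be the intermediate extension to $\Sym^{n}$ of the local system $V^{\otimes n}\otimes\sgn$ on the reduced divisors.
Intermediate extensions and nearby cycles are always shifted so as to be perverse.

Let $\mathcal{V}$ be a linear abelian braided category with biexact tensor product.
A {\em factorizable sheaf} is a family of $\mathcal{V}$-valued perverse sheaves $\cF_{n}$ on $\Sym^{n}$, smooth along the stratification by multiplicities, with $\cF_{0}=\one$.
It is equipped with isomorphisms $\cF_{k+l}\simeq\cF_{k}\boxtimes\cF_{l}$ on $\Sym^{k}U\times\Sym^{l}U'$, for all disjoint discs $U,U'$.
These must be associative, and locally constant as the discs move, the tensor product of the values being transported by the braiding.

\begin{theorem}[{\cite[Section 3.3]{KS}}]\label{1.2}
There is an equivalence $L$ from graded bialgebras $A$ in $\mathcal{V}$ with $A(0)=\one$ to factorizable sheaves.
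It takes $\gB(V)$ to $(\cI_{n})$.
The stalk and the costalk of $L(A)_{n}$ at the origin are computed by the degree $n$ parts of the bar complex and of the cobar complex of $A$, respectively.
\end{theorem}

The functor $L$ is given by explicit complexes made of tensor products of the $A(n)$, so it commutes with exact braided tensor functors.

We take for $\mathcal{V}$ the category $\cC\oplus\epsilon\,\cC$ with $\epsilon^{2}=0$.
Let $\cG$ be the category of factorizable sheaves of the form $\cI\oplus\epsilon\cM$, with morphisms equal to the identity on $\cI$.
An object of $\cG$ is thus a family $\cM=(\cM_{n})_{n\geq1}$ with factorization isomorphisms
\begin{equation}\label{eq1.4}
\cM_{k+l}\simeq(\cM_{k}\boxtimes\cI_{l})\oplus(\cI_{k}\boxtimes\cM_{l}).
\end{equation}
The category $\cG$ is abelian, with kernels and cokernels taken termwise.

\begin{proposition}\label{1.3}
$\cG$ is equivalent to the category of Yetter-Drinfeld modules $M=\bigoplus_{n\geq1}M(n)$ over $B$, not necessarily finite.
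If $\cM$ corresponds to $M$, then $H_{i}(M)(n)$ is the $(-1-i)$th cohomology of the stalk of $\cM_{n}$ at the origin, and $H^{i}(M)(n)$ is the $(1+i)$th cohomology of the costalk.
\end{proposition}
\begin{proof}
A bialgebra $B\oplus\epsilon A'$ is the same as a Hopf bimodule $A'$ over $B$.
By \cite{BD}, Hopf bimodules are equivalent to Yetter-Drinfeld modules, via $A'=M\otimes B$.
The $\epsilon$-part of the bar complex computes $\one\otimes^{L}_{B}A'\otimes^{L}_{B}\one=\one\otimes_{B}^{L}M$, shifted by one.
The cobar complex is treated dually.
\end{proof}

Objects of $\cG$ will arise as follows.
Suppose given perverse sheaves $\cK_{n}$ $(n\geq0)$ on $\C\times\Sym^{n}=\{(x,D)\}$, invariant under translation, which factorize as $\cK_{k}\boxtimes\cI_{l}$ when $x$ and $k$ points of $D$ lie in one disc and the other $l$ points in another.
For $a\geq1$, the direct images under the finite maps
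\[ \pi_{a}:\C\times\Sym^{n}\to\Sym^{n+a},\qquad (x,D)\mapsto D+a[x] \]
form an object $\pi_{a*}\cK$ of $\cG$.
The two summands in (\ref{eq1.4}) correspond to the two discs in which $x$ may lie.
Let $\cU(a)$ be the object obtained from $\cK_{n}=\C_{\C}[1]\boxtimes\cI_{n}$.
The corresponding module has $H_{i}(M)\simeq H_{i}(\one)\langle a\rangle$.
By (\ref{eq1.2}), it is the trivial module $\one\langle a\rangle$.

\section{Symmetric algebras acting on Hodge-Lefschetz spaces}

\begin{definition}\label{2.1}
A {\em polarized Hodge-Lefschetz space} is a finite-dimensional space $\bM=\bigoplus\bM^{p,q}$, where $p,q\in\Q$ and the {\em weight} $p+q$ is an integer, with an operator $N$ of type $(-1,-1)$ and a non-degenerate sesquilinear form $S$, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $N^{l}$ maps the part of weight $l$ isomorphically onto the part of weight $-l$, for all $l\geq0$,
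\item $S(Nx,y)=S(x,Ny)$, and $S$ pairs $\bM^{p,q}$ only with $\bM^{-q,-p}$,
\item $S(N^{l}x,x)\in(-1)^{p}\,\R_{>0}$ if $0\neq x\in\bM^{p,q}$ is {\em primitive}, that is, $l=p+q\geq0$ and $N^{l+1}x=0$.
\end{enumerate}
\end{definition}

Our forms are linear in the first variable.
Define $\varphi^{\dagger}$ by $S(\varphi x,y)=S(x,\varphi^{\dagger}y)$.
By (ii), if $\varphi$ has type $(a,b)$, then $\varphi^{\dagger}$ has type $(b,a)$.

\begin{proposition}\label{2.2}
Let $E\subset\End\bM$ be a bigraded subalgebra which is stable under $\dagger$ and contains $N$ in its center.
If $E$ is symmetric, there is $u\in E$ of weight $0$ with $u^{2}=1$, such that $u\varphi u=(-1)^{k}\varphi$ for all $\varphi\in E$ of weight $k$.
\end{proposition}
\begin{proof}
Since $E$ commutes with $N$, its weights are $\leq0$ by (i), and its part $E_{0}$ of weight $0$ acts faithfully on the space of primitives.
That space has an inner product by (iii), and $E_{0}$ is stable under the corresponding adjunction.
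So $E_{0}$ is semisimple, and the radical of $E$ is the part of negative weight.
The grading of $E_{0}$ by $p$ is given by an inner derivation, implemented by a self-adjoint element.
A maximal commutative self-adjoint subalgebra containing this element gives a decomposition $1=\sum e_{i}$ into orthogonal primitive idempotents of type $(0,0)$, with $e_{i}^{\dagger}=e_{i}$.

The module $Ee_{i}$ is injective, with simple socle.
As $\bM$ is faithful, some bihomogeneous $v_{i}\in e_{i}\bM$ is not killed by this socle.
Then $Ee_{i}\simeq Ev_{i}$ is a graded direct summand of $\bM$, and so satisfies (i).
Let $m_{i}$ be the weight of $v_{i}$.
It follows that the lowest weight of $Ee_{i}$ is $-2m_{i}$, and that the part of $e_{i}Ee_{i}$ of this weight is spanned by $N^{m_{i}}e_{i}\neq0$.
Let $\tau$ be a symmetrizing form.
Since $N^{m_{i}}e_{i}$ is killed by the radical, non-degeneracy gives
\[ t_{i}:=\tau(N^{m_{i}}e_{i})\neq0. \]

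Let $0\neq\varphi\in e_{j}Ee_{i}$ be homogeneous.
As $E\varphi$ includes the socle of $Ee_{i}$, there is a homogeneous $\chi\in e_{i}Ee_{j}$ with $\chi\varphi=N^{m_{i}}e_{i}$.
Then $\tau(\varphi\chi)\neq0$, whence $m_{j}\geq m_{i}$.
Using $\varphi^{\dagger}$ as well, we get $m_{i}=m_{j}=:m$.

By the Lefschetz decomposition of $e_{j}Ev_{i}$, the space $e_{j}Ee_{i}$ is generated over $\C[N]$ by elements $\varphi\neq0$ of some type $(-a,-b)$, with $k=a+b\leq m$ and $N^{m-k+1}\varphi=0$.
For such a $\varphi$, both $\varphi v_{i}$ and $\varphi^{\dagger}v_{j}$ are non-zero primitives of weight $m-k$.
Write
\[ N^{m-k}\varphi^{\dagger}\varphi=\alpha N^{m}e_{i},\qquad N^{m-k}\varphi\varphi^{\dagger}=\beta N^{m}e_{j}. \]
Then
\begin{align*}
S(N^{m-k}\varphi v_{i},\varphi v_{i})&=\bar{\alpha}\,S(N^{m}v_{i},v_{i}),\\
S(N^{m-k}\varphi^{\dagger}v_{j},\varphi^{\dagger}v_{j})&=\beta\,S(N^{m}v_{j},v_{j}).
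\end{align*}
By (iii), $\alpha\in(-1)^{a}\R_{>0}$ and $\beta\in(-1)^{-b}\R_{>0}$.
Since $\tau$ is a trace, $\alpha t_{i}=\beta t_{j}$.
Therefore
\[ t_{j}/t_{i}\in(-1)^{k}\R_{>0}. \]
As $N$ has even weight, this holds for every weight $-k$ of $e_{j}Ee_{i}$.
Choose a function $s:\C^{\times}\to\{\pm1\}$ which is constant on rays and satisfies $s(-z)=-s(z)$.
The element $u=\sum s(t_{i})e_{i}$ has the required property.
\end{proof}

\section{Hodge structures on braided fusion categories}

For $\mu\in\Lambda$ and a sequence $w=(\lambda_{1},\dotsc,\lambda_{n})$ in $\Lambda$, let $\bV(\mu;w)$ be the local system with fiber $\Hom(\mu,\lambda_{1}\otimes\dotsb\otimes\lambda_{n})$.
There is an integer $r\geq1$ such that the $r$th power of every full twist in $\cC$ is the identity.
The $\bV(\mu;w)$ are then pulled back from local systems on compact moduli stacks of $r$-twisted stable curves of genus zero \cite[Section 2]{G2}.
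On the boundary divisor where the points carrying $w'$ come together, composition of morphisms gives the {\em gluing isomorphism}
\[ \bV(\mu;w,w')\simeq\bigoplus_{\nu\in\Lambda}\bV(\mu;w,\nu)\otimes\bV(\nu;w'). \]

\begin{theorem}[Godfard \cite{G1}, \cite{G2}]\label{3.1}
The $\bV(\mu;w)$ carry polarizable complex variations of Hodge structure $\bV=\bigoplus_{p\in\Q}\bV^{p}$ on these stacks, compatible with gluing, permutations and insertion of $\one$.
Two such systems differ on each $\bV(\mu;w)$ by a constant shift of $p$.
\end{theorem}

We fix such a system, and give $\bV^{p}$ the type $(p,-p)$.
A {\em polarization} is a flat sesquilinear form $h$ for which the $\bV^{p}$ are orthogonal and $h(v,v)\in(-1)^{p}\R_{>0}$ for $0\neq v\in\bV^{p}$.
We need to choose polarizations coherently.
If $\cC$ is unitary, we can simply take $\bV=\bV^{0}$ with its inner product.

\begin{proposition}\label{3.2}
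If $\cC$ is non-degenerate, the $\bV(\mu;w)$ have polarizations compatible with gluing and permutations.
\end{proposition}
\begin{proof}
Let $\bar{\cC}$ be the complex conjugate category, and set $D_{\lambda}=\lambda\boxtimes\bar{\lambda}$ in $\cC\boxtimes\bar{\cC}$.
Let $F$ be the free commutative algebra on $\bigoplus_{\lambda}D_{\lambda}$, that is, the direct sum of the braid group coinvariants of its tensor powers.
Then $R=\Hom(\one,F)$ is a commutative algebra, graded by unordered sequences $w\in\mathbb{N}^{\Lambda}$.
Linear forms on $R_{w}$ are the same as flat, permutation-invariant sesquilinear forms on $\bV(\one;w)$.

Let $Q_{w}\subset R_{w}$ consist of the non-empty sums of elements $(-1)^{-p}v\otimes\bar{v}$, where $v\neq0$ lies in some fiber of $\bV(\one;w)^{p}$.
A polarization, averaged over permutations, is positive on $Q_{w}$; so $0\notin Q_{w}$.
By gluing, $Q_{w}Q_{w'}\subset Q_{w+w'}$.
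Hence no element of $Q_{w}$ is nilpotent.
Choose $c_{\lambda}\in Q_{\lambda+\lambda^{*}}$, and let $d$ be the degree of $c=\prod_{\lambda}c_{\lambda}$.
As $R$ has countable dimension, the Nullstellensatz gives
\begin{equation}\label{eq3.1}
\text{for each $q\in Q_{w}$, a character $\chi$ of $R$ with $\chi(c)\chi(q)\neq0$.}
\end{equation}

First, we attach forms to any character $\chi$ with $\chi(c)\neq0$.
Let $A$ be the quotient of $F$ by the largest ideal whose invariant part lies in $\ker\chi$.
Then $A$ is simple, $\Hom(\one,A)=\C$, and each $D_{\lambda}$ embeds in $A$.

We show that $A$ has finite length, by a growth argument in the manner of \cite{De}.
Let $Y$ be simple, and let $a_{1},\dotsc,a_{s}\in\Hom(Y,A)$ be linearly independent.
By simplicity of $A$, there is a dual system in $\Hom(Y^{*},A)$ for the pairing given by the product.
Pairing with it shows that the products $a_{i_{1}}\dotsb a_{i_{n}}\in\Hom(Y^{\otimes n},A)$ are linearly independent.
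By commutativity, the braid group permutes them through the symmetric group $\mathfrak{S}_{n}$.
So $\FP(Y)^{2n}\geq\dim\End(Y^{\otimes n})$ is at least the dimension of the image of $\C\mathfrak{S}_{n}$ in $\End((\C^{s})^{\otimes n})$.
The latter is $s^{2n}$ up to a polynomial factor, whence $s\leq\FP Y$.

A simple algebra in a fusion category has semisimple module category \cite{CST}.
So $A$ is a connected \'etale algebra, and $\FP(A)^{2}\leq\FP(\cC\boxtimes\bar{\cC})$ by \cite[Corollary 3.32]{DMNO}.
This forces $A=\bigoplus_{\lambda}D_{\lambda}$.
The products $D_{\lambda_{1}}\otimes\dotsb\otimes D_{\lambda_{n}}\to D_{\mu}$ are sesquilinear forms $h_{\chi}$ on the $\bV(\mu;w)$, equal to $\chi$ for $\mu=\one$ when $D_{\one}$ is identified with the unit of $A$.
They are flat and permutation-invariant by commutativity, and compatible with gluing by associativity.
By \cite[Theorem 3.6]{DNO}, $A$ is the canonical algebra of a braid-reversing equivalence between $\cC$ and $\bar{\cC}$.
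Its products are therefore composition pairings, and the $h_{\chi}$ are non-degenerate.
There are finitely many such equivalences up to isomorphism \cite[Theorem 2.31]{ENO1}.
Hence there are finitely many such $\chi$, up to the rescaling action of $(\C^{\times})^{\Lambda}$.

The forms $h_{\chi}$ identify the system $\bV$ with its conjugate dual.
By the uniqueness in Theorem \ref{3.1}, $h_{\chi}$ pairs $\bV(\mu;w)^{p}$ only with $\bV(\mu;w)^{p+\delta}$, for a constant $\delta$.
Non-degeneracy forces $\delta=0$.

Next, we choose $\chi$ to be positive.
Take representatives $\chi_{1},\dotsc,\chi_{f}$ with $\chi_{i}(c)=1$.
The images of $Q_{d},Q_{2d},\dotsc$ in $\C^{f}$ form an increasing sequence; let $Q$ be their union.
It is a convex cone containing $1$ and closed under products, and $0\notin Q$ by (\ref{eq3.1}).
The dual cone of $Q$, taken in the dual of its real span, is non-zero, closed and pointed.
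The elements of $Q$ act on it by commuting operators.
By the Perron-Frobenius theorem for cones they have a common eigenvector in it.
The eigenvalue is a real character of the span of $Q$, non-negative on $Q$, and it is the restriction of a coordinate of $\C^{f}$.
Thus some $\chi=\chi_{i}$ is non-negative on all $Q_{kd}$.

Suppose $\bV(\one;w)\neq0$.
Adding pairs $\lambda+\lambda^{*}$ to the dual of $w$, we find $w'$ with $\bV(\one;w')\neq0$ and $w+w'\in\mathbb{N}d$.
Since $h_{\chi}$ is non-degenerate and $\delta=0$, $\chi$ does not vanish identically on $Q_{w}$ or on $Q_{w'}$.
Hence $\chi(Q_{w})\subset z_{w}\R_{\geq0}$ for a unique $z_{w}$ of modulus $1$.
The map $w\mapsto z_{w}$ is multiplicative, so it extends to a character of $\Z^{\Lambda}$.
After rescaling $\chi$, all $z_{w}=1$.
Then $h_{\chi}$, being non-degenerate, polarizes each $\bV(\one;w)$.
It polarizes $\bV(\mu;w)$ too, because $\bV(\one;\mu^{*},\mu)\otimes\bV(\mu;w)$ is a boundary value of $\bV(\one;\mu^{*},w)$.
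\end{proof}

By a {\em Hodge module} we mean one of Saito's algebraic mixed Hodge modules with real coefficients, equipped with an action of $\C$.
It has an underlying complex perverse sheaf.
To accommodate rational $p$, we also admit finite direct sums of formal shifts of the types by $(t,-t)$, $t\in\Q$.
Such a shift multiplies polarizations by $(-1)^{t}$, and for $t=1$ it is identified with tensoring by the line of type $(1,-1)$.
It has no effect on weights.
By Deligne's splitting we identify each mixed Hodge structure with its associated bigraded space, compatibly with morphisms and tensor products.

We use the following facts from \cite{S1}, \cite{S2}, \cite{S3}.
\begin{enumerate}
\renewcommand{\labelenumi}{(H\arabic{enumi})}
\item The space $\Hom(\cM,\cM')$ of morphisms of underlying perverse sheaves has a mixed Hodge structure.
Morphisms into it from a mixed Hodge structure $T$ correspond to morphisms $T\otimes\cM\to\cM'$ of Hodge modules.
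It is pure of weight $w'-w$ if $\cM,\cM'$ are pure of weights $w,w'$.
\item The intermediate extension of a polarized variation with finite local monodromy is pure and polarized.
Finite direct images and external products preserve these properties.
\item Let $\cF$ be pure of weight $w$ and polarized, and let $\cP$ be a finite direct image of the unipotent nearby cycles $\psi_{f}\cF$.
Then $\cP$ is a Hodge module with a non-degenerate sesquilinear pairing, for which the weight filtration $W$ is self-dual.
The object $\gr^{W}\cP$ is a direct sum of intermediate extensions.
Take the fiber of its part with a given $e$-dimensional strict support at a general point, shift the types by $(0,e+1-w)$, and rescale the pairing by a constant depending only on $e,w$.
The result is a polarized Hodge-Lefschetz space, in which $N$ is a universal scalar multiple of the logarithm of the monodromy.
\end{enumerate}

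\begin{lemma}\label{3.3}
(1) For a Hodge module $\cM$, $\gr^{W}\End(\cM)$ acts faithfully on $\gr^{W}\cM$.

(2) Let $\cM$ be pure of weight $w$ on $\Sym^{n}$, and smooth along the stratification by multiplicities.
The $j$th cohomology of its stalk at the origin is pure of weight $w+j$.
\end{lemma}
\begin{proof}
(1) By (H1), the endomorphisms which map each $W_{j}$ into $W_{j+k}$ form a mixed Hodge substructure.
The $k$th quotient of this filtration embeds in the space $\bigoplus_{j}\Hom(\gr_{j}^{W}\cM,\gr^{W}_{j+k}\cM)$, which is pure of weight $k$.
So this is the weight filtration.

(2) Dilations contract $\Sym^{n}$ to the origin, so the stalk equals $R\Gamma(\Sym^{n},\cM)$.
The stalk has weights $\leq w$, and the global cohomology has weights $\geq w$.
\end{proof}

\section{Constructing projective modules from nearby cycles}

\begin{notation}\label{4.1}
Until Theorem \ref{4.7}, $\cC$ is non-degenerate and polarized as in Proposition \ref{3.2}.
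Choose a root of unity $\zeta$ of order greater than $rn_{B}$.
For an invertible function $g$, let $[g]$ be the pullback by $g$ of the rank one local system on $\C^{\times}$ with monodromy $\zeta$.
Given $X\in\cC$, let $\cF_{n}$ be the intermediate extension to $\C^{2}\times\Sym^{n}=\{(x,y,D)\}$ of
\[ X\otimes V^{\otimes n}\otimes\sgn\otimes[D(x)/D(y)], \]
where $X$ is placed at $x$, and the copies of $V$ at the points of $D$.
If $x,y$ lie in a disc and $z$ lies outside it, $(x-z)/(y-z)$ has a canonical logarithm.
Hence $\cF_{k+l}$ factorizes as $\cF_{k}\boxtimes\cI_{l}$ when $x,y$ lie in the same disc.
The nearby cycles along $f=y-x$ inherit the factorization.
So for $a\geq1$ we have an object
\[ \cP(X,a)=\pi_{a*}\psi_{f}\cF\ \in\ \cG. \]
\end{notation}

All our sheaves are locally constant along the orbits of the dilations.
Transport around these orbits gives a natural automorphism $\theta$ of each of them, which acts trivially on the stalk at a fixed point.

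\begin{lemma}\label{4.2}
Let $\cK_{n}$ be the intermediate extension to $\Sym^{n}$ of $X\otimes V^{\otimes n}\otimes\sgn\otimes[D(0)^{\pm1}]$, with $X$ placed at $0$.
For $n\geq1$, its stalk at the origin is zero.
\end{lemma}
\begin{proof}
On $\cK_{n}$ we have $\theta^{r}=\zeta^{\pm nr}$.
This proves the lemma for $n\leq n_{B}$.

To treat all $n$, we absorb the twist into the category.
Replace $\cC$ by its product with a pointed braided fusion category, $V$ by $V\boxtimes g$ and $X$ by $X\boxtimes g'$, where $g$ has trivial self-braiding and double braiding $\zeta^{\pm1}$ with $g'$.
The Nichols algebra keeps its top degree.
Extend the $\cK_{n}$ to $\C\times\Sym^{n}$ by translation, and apply $\pi_{1*}$.
Proposition \ref{1.3} gives a module $M$ with $M(1)=X\boxtimes g'$.
For $n\geq1$, $\cK_{n}$ has no quotient supported at the origin, so $H_{0}(M)(n+1)=0$.
Hence $B\otimes M(1)\to M$ is surjective.
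Its kernel lies in degrees $\leq n_{B}+1$, where $H_{1}(M)$ vanishes by the first paragraph.
So the kernel is zero, and $M$ is free on $M(1)$.
Proposition \ref{1.3} now gives the result.
\end{proof}

\begin{proposition}\label{4.3}
$\cP(X,a)$ corresponds to a projective object of $\cO$ whose lowest component is $X$, in degree $a$.
\end{proposition}
\begin{proof}
Let $M$ be the corresponding module.
Since $\cF_{0}$ is constant with fiber $X$, the lowest component is as stated.

Let $\cF_{n}'$ be the perverse sheaf on $\Sym^{n}$ obtained from $\cF_{n}$ by setting $x=0$, $y=1$.
The function $f$ is homogeneous, so its Milnor fiber at the origin may be replaced by $f^{-1}(1)\simeq\C\times\Sym^{n}$.
Hence the stalk and the costalk of $\psi_{f}\cF_{n}$ at the origin are direct summands of
\begin{equation}\label{eq4.1}
R\Gamma(\Sym^{n},\cF_{n}')[1]\quad\text{and}\quad R\Gamma_{c}(\Sym^{n},\cF_{n}')[-1],
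\end{equation}
respectively.

We claim that $R\Gamma(\Sym^{n},\cF_{n}')$ is concentrated in degree $0$.
It lies in degrees $\leq0$ by Artin's vanishing theorem.
Let $j:\Sym^{n}\to\Sym^{n}\mathbb{P}^{1}=\mathbb{P}^{n}$ be the inclusion; then $Rj_{*}\cF_{n}'$ is perverse.
Consider the open set where $k$ points lie in a small disc about $1$, and the others outside its closure.
There, $\cF_{n}'$ is a direct sum of external products, whose first factors are components of the sheaf $\cK_{k}$ of Lemma \ref{4.2} for $X=\one$, translated to $1$.
The same then holds for $Rj_{*}\cF_{n}'$.
So its stalks vanish on the hyperplane of divisors containing $1$.
Its cohomology is therefore the compactly supported cohomology of the complement of this hyperplane.
That complement is affine, so the cohomology lies in degrees $\geq0$.
This proves the claim.

As $\cF_{n}'$ is dual to its complex conjugate, the claim holds for $R\Gamma_{c}$ too.
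By (\ref{eq4.1}) and Proposition \ref{1.3}, $M$ is free and cofree.

It remains to show that $M$ is finite.
Measure Euler characteristics by $\FP$, and let $b_{m}$ be that of the stalk of $\cI_{m}$ at the origin.
By Theorem \ref{1.2} and (\ref{eq1.2}), $\sum b_{m}t^{m}=(\ch B)^{-1}$.
The stalk of $\cF_{n}'$ at $D=\sum m_{z}[z]$ vanishes if $D$ contains $0$ or $1$, by Lemma \ref{4.2}.
Otherwise its Euler characteristic is $\FP(X)\prod_{z}b_{m_{z}}$.
Integration with respect to the Euler characteristic gives
\[ \sum_{n}\chi_{c}(\Sym^{n},\cF_{n}')\,t^{n}=\FP(X)\Bigl(\sum_{m}b_{m}t^{m}\Bigr)^{\chi(\C\setminus\{0,1\})}=\FP(X)\ch B. \]
Hence $R\Gamma_{c}(\Sym^{n},\cF_{n}')=0$ for $n>n_{B}$.
So $H^{0}(M)$ is finite, and $M\in\cO$.
Lemma \ref{1.1} (1) completes the proof.
\end{proof}

To express factorization in Hodge theory, we send one of the two discs to infinity.
Given $k,l$, let $U\subset\C\times\Sym^{k}\times\Sym^{l}$ be the Zariski open set of those $(s,D,D')$ for which $s=0$, or $D$ is disjoint from the translate $D'_{s}$ of $D'$ by $s^{-r}$.
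For $s\neq0$ put $g(s,D,D')=D+D'_{s}$.
The map $g$ is smooth, so
\[ \mathrm{Sp}=\psi_{s}\circ g^{*}[1] \]
is an exact functor on perverse sheaves and on Hodge modules.
The $r$th power of the double braiding is trivial.
Hence for $\cM\in\cG$, the sheaf $g^{*}\cM_{k+l}$ is constant in $s$ near $s=0$, and (\ref{eq1.4}) gives
\begin{equation}\label{eq4.2}
\mathrm{Sp}\,\cM_{k+l}\simeq(\cM_{k}\boxtimes\cI_{l})\oplus(\cI_{k}\boxtimes\cM_{l}).
\end{equation}
The space of pairs of disjoint discs is connected.
So a family of morphisms is compatible with (\ref{eq1.4}) if and only if it is compatible with (\ref{eq4.2}).

Decompose $V$ and $X$ into simple objects.
By Section 3, $\cI_{n}$ and $\cF_{n}$ become polarized pure Hodge modules.
External products of $\cC$-valued Hodge modules are formed using the polarized Hodge structures $\bV(\mu;\lambda,\lambda')$.
In forming $\cP(X,a)$ we shift the types of $\cF$ by $(0,a)$.
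Then $\cP(X,a)_{n}$ comes from a module of weight $n+2$, whatever $a$ is.

\begin{definition}\label{4.4}
A {\em Hodge object} is an $\cM\in\cG$ which corresponds to a finite module, with Hodge module structures on the $\cM_{n}$ for which all the maps (\ref{eq4.2}) are isomorphisms of Hodge modules.
\end{definition}

Hodge objects are closed under direct sums, under tensoring with mixed Hodge structures, and under kernels of morphisms which respect the Hodge module structures.

\begin{lemma}\label{4.5}
(1) $\cU(a)$ and $\cP(X,a)$ are Hodge objects.

(2) For Hodge objects $\cM,\cM'$, the space $\Hom_{\cG}(\cM,\cM')$ is a mixed Hodge substructure of $\prod_{n\leq n_{0}}\Hom(\cM_{n},\cM_{n}')$, for all large $n_{0}$.
Composition and evaluation respect the Hodge structures.
\end{lemma}
\begin{proof}
(1) Form $U$ and $g$ as above, with $(x,y,D)$ in place of one of the two divisors.
Notice that $f\circ g=f$.
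Pull back the variation defining $\cF_{k+l}$.
The factor of $D(x)/D(y)$ coming from the other divisor is regular at $s=0$, with value $1$.
By Theorem \ref{3.1}, the variation therefore extends generically across $s=0$, and restricts there to the variation defining $\cF_{k}\boxtimes\cI_{l}$.
Let $\tilde{\cF}$ be its intermediate extension to $U$, and let $i$ be the inclusion of $s=0$.
Near $s=0$ the perverse sheaf underlying $\tilde{\cF}$ is constant in $s$.
So $i^{*}\tilde{\cF}[-1]$ is again an intermediate extension, and equals $\cF_{k}\boxtimes\cI_{l}$ as a Hodge module.
The sheaf $\psi_{f}\tilde{\cF}$ is also constant in $s$ near $s=0$.
Hence
\[ \mathrm{Sp}\,\psi_{f}\cF_{k+l}=i^{*}\psi_{f}\tilde{\cF}[-1]\simeq\psi_{f}\,i^{*}\tilde{\cF}[-1]=\psi_{f}\cF_{k}\boxtimes\cI_{l}. \]
The middle isomorphism respects the Hodge structures.
Indeed, $\psi_{f}$ is the kernel of $j_{!}\to j_{*}$, for the inclusion $j$ of $f\neq0$, applied to the tensor product with a large unipotent Jordan block \cite{Be}, \cite{S3}; and the base change maps for $j_{!},j_{*}$ are maps of Hodge modules.
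All these functors commute with the finite direct image $\pi_{a*}$.
This proves the assertion for $\cP(X,a)$.
For $\cU(a)$, omit $y$ and $\psi_{f}$.

(2) By (H1), the functors $\mathrm{Sp}$ and $-\boxtimes\cI_{l}$ induce morphisms of mixed Hodge structures on the spaces $\Hom$.
So compatibility with (\ref{eq4.2}), for $k+l\leq n_{1}$, defines a substructure of $\prod_{n\leq n_{1}}\Hom(\cM_{n},\cM_{n}')$.
Its image in $\prod_{n\leq n_{0}}$ stabilizes, as $n_{1}$ grows, to the image of $\Hom_{\cG}(\cM,\cM')$.
This last space is finite-dimensional, so it embeds for large $n_{0}$.
The rest follows from (H1).
\end{proof}

\begin{proposition}\label{4.6}
Let $\cP$ be a finite direct sum of objects $\cP(X,a)$, and let $E=\End_{\cG}(\cP)$.
There is $u\in E$ of weight $0$ with $u^{2}=1$, such that $u\varphi u=(-1)^{k}\varphi$ for all $\varphi\in E$ of weight $k$.
\end{proposition}
\begin{proof}
We verify the assumptions of Proposition \ref{2.2}.
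By Proposition \ref{4.3} and Lemma \ref{1.1}, $E\simeq\gr^{W}E$ is symmetric.
Let $\bM$ be the direct sum of the polarized Hodge-Lefschetz spaces which (H3) attaches to the components of $\gr^{W}\cP_{n}$, over all strata and all $n\leq n_{0}$.
For large $n_{0}$, $\gr^{W}E$ is a bigraded subalgebra of $\End\bM$, by Lemmas \ref{3.3} (1) and \ref{4.5} (2).

The monodromy $T$ of $\psi_{f}$ is compatible with factorization, so $N\in E$.
We have $\theta^{r}=1$ on $\cF_{n}$, and $f$ is homogeneous of degree $1$.
Hence $\theta^{r}=T^{\pm r}$ on $\cP_{n}$, with a sign which depends only on conventions.
Since $\theta$ commutes with all morphisms, $N$ is central.

It remains to show that $E$ is stable under $\dagger$.
By Proposition \ref{3.2}, the factorization of $\cF$ respects the pairings on the open stratum, and hence everywhere.
The functors $\psi_{f}$ and $\pi_{a*}$ commute with duality, and with external product by $\cI_{l}$.
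So on each $\cP(X,a)$, (\ref{eq1.4}) carries the pairing to the orthogonal sum of the two product pairings, up to powers of $\sqrt{-1}$ coming from sign conventions.
These powers do not depend on $X,a$, because they are determined by the positivity in (H3), which holds on both sides of (\ref{eq4.2}).
If $\varphi=(\varphi_{n})\in E$, it follows that $\varphi_{k+l}^{\dagger}$ factorizes as $(\varphi_{k}^{\dagger}\boxtimes1)\oplus(1\boxtimes\varphi_{l}^{\dagger})$.
Thus $\varphi^{\dagger}\in E$.
Since $W$ is self-dual, $\gr^{W}E$ is stable under $\dagger$ too.
\end{proof}

\begin{theorem}\label{4.7}
Let $B$ be a finite Nichols algebra in any braided fusion category $\cC$ over $\C$.
Forgetting the internal grading, we have
\[ \Hom_{\cC}(\Tor^{B}_{i}(\one,\one),\Tor_{j}^{B}(\one,\one))=0\quad\text{whenever $i-j$ is odd.} \]
\end{theorem}
\begin{proof}
First, fix $Y\in\Lambda$ and $n\geq0$.
We prove that the $i$ for which $Y$ occurs in $H_{i}(\one)(n)$ all have the same parity.
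Only $i\leq n$ can occur.
Embedding $\cC$ in its center, we may suppose that it is non-degenerate.

Place $Y$ in degree $n$.
Take the terms of index $\leq n+1$ of a projective resolution of $\one$ in $\cO$, and the two terms of a projective presentation of $\nabla(Y)$.
After a shift $\langle a\rangle$ with $a$ large, all lie in positive degrees.
By Lemma \ref{1.1} (2) and Proposition \ref{4.3}, there is a $\cP$ as in Proposition \ref{4.6} such that each of them is a direct summand of a power of $\cP$.
Define Hodge objects by
\[ C_{0}=\cU(a),\qquad F_{j}=\Hom_{\cG}(\cP,C_{j})\otimes\cP,\qquad C_{j+1}=\ker(F_{j}\to C_{j}). \]
By Schanuel's lemma, the evaluation $F_{j}\to C_{j}$ is surjective for $j\leq n+1$.

For a Hodge object $\cM$ corresponding to $M$, put
\[ K_{i}(\cM)=\Hom_{\cC}(Y,H_{i}(M)(n+a)). \]
By Proposition \ref{1.3} these are stalk cohomologies, so they form a homological functor with values in mixed Hodge structures.
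We have $K_{i}(F_{j})=0$ for $i\neq0$, and $K_{0}(F_{j})=\Hom_{\cG}(\cP,F_{j})\otimes_{E}K_{0}(\cP)$.
The $\Hom_{\cG}(\cP,F_{j})$ begin a free resolution of $\Hom_{\cG}(\cP,\cU(a))$.
Therefore
\begin{equation}\label{eq4.3}
K_{i}(\cU(a))\simeq\Tor_{i}^{E}\bigl(\Hom_{\cG}(\cP,\cU(a)),K_{0}(\cP)\bigr)\qquad(i\leq n),
\end{equation}
as spaces graded by weight.

Both $E$-modules in (\ref{eq4.3}) are indecomposable.
The first is simple.
By (\ref{eq1.3}), the second is dual to $\Hom(\cP,\nabla(Y)\langle a\rangle)$, whose endomorphism algebra is $\End\nabla(Y)=\C$ by the choice of $\cP$.
On any graded $E$-module, the action of $u$ followed by the sign $(-1)^{\text{weight}}$ is a natural $E$-linear involution, by Proposition \ref{4.6}.
On each of our two modules it is thus a scalar $\pm1$.
The first module has a graded projective resolution on which the involution is the same scalar.
Since $xu\otimes uy=x\otimes y$ over $E$, all the weights in (\ref{eq4.3}), for all $i$, have the same parity.

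On the other hand, $\cU(a)_{n+a}$ is pure, say of weight $w$.
By Lemma \ref{3.3} (2), $K_{i}(\cU(a))=\Hom(Y,H_{i}(\one)(n))$ is pure of weight $w-1-i$.
This proves the first assertion.

Now suppose that $Y$ occurs in $H_{i}(\one)(n)$ and in $H_{j}(\one)(n')$.
Let $B'$ be the external product of the quantum lines $\C[x]/(x^{2})$ and $\C[y]/(y^{3})$, in the product $\cC'$ of the braided categories of $\Z/2$-graded and $\Z/3$-graded spaces in which they live.
For $\C[x]/(x^{\ell})$, $\Tor_{2k}$ is the unit object in degree $k\ell$.
So for each $m\geq2$, $\one$ occurs in degree $m$ in some even $\Tor$ of $B'$.
The algebra $B\boxtimes B'$ is a finite Nichols algebra in $\cC\boxtimes\cC'$; cf.\ \cite[Proposition 2.4]{M3}.
Choose $m,m'\geq2$ with $n+m=n'+m'$.
By the K\"unneth formula, $Y\boxtimes\one$ occurs in this one degree in two $\Tor$'s of $B\boxtimes B'$, whose indices are congruent to $i$ and $j$ modulo $2$.
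By the first assertion, $i-j$ is even.
\end{proof}

\section{Constructing Hopf algebras and tensor categories from Nichols algebras}

By Theorem \ref{4.7} and (\ref{eq1.1}), every finite Nichols algebra $B=\gB(V)=TV/I$ satisfies
\begin{equation}\label{eq5.1}
\Hom_{\cC}(I/(VI+IV),V)=0,\qquad\Hom_{\cC}(\Tor_{3}^{B}(\one,\one),\one)=0.
\end{equation}
The second space is the third cohomology of the Hochschild complex $\Hom_{\cC}(B^{\otimes\bullet},\one)$.
A coalgebra in $\cC$ is {\em connected} if its coradical is $\one$.
The next proof follows ideas of \cite{AS2}, \cite{AKM} and \cite{Me}.

\begin{proposition}\label{5.1}
Let $\cC$ be a braided fusion category over $\C$.

(1) Every finite pre-Nichols algebra in $\cC$ is a Nichols algebra.

(2) Every connected bialgebra $R$ in $\cC$ is isomorphic to $\gB(P(R))$.
\end{proposition}
\begin{proof}
(1) Let $R$ be a finite pre-Nichols algebra of $V$.
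Suppose that the kernel of $R\to\gB(V)$ is non-zero, and let $W$ be its lowest component.
Then $W$ consists of primitives, and is a quotient of $I/(VI+IV)=\Tor_{2}^{\gB(V)}(\one,\one)$.
In the graded Hopf algebra associated to the coradical filtration of $R$, the subobject $V\oplus W$ of degree $1$ generates $B'=\gB(V\oplus W)$.
So $B'$ is finite.
As $\gB(V)$ is a retract of $B'$, $W$ occurs in $\Tor_{2}^{B'}(\one,\one)$.
It also occurs in $\Tor_{1}^{B'}(\one,\one)$.
This contradicts Theorem \ref{4.7}.

(2) Put $V=P(R)$.
The dual of $\gr R$ is a finite pre-Nichols algebra, so $\gr R=\gB(V)$ by (1).
Hence the bialgebra map $TV\to R$ is surjective.
Suppose that it kills $I(m)$ for all $m<n$.
Then it maps $I(n)$ into $P(R)=V$, and kills $(VI+IV)(n)$.
By (\ref{eq5.1}) it kills $I(n)$.
By induction we get a surjection $\gB(V)\to R$ between objects of the same length.
\end{proof}

Recall that a $2$-cocycle $\sigma$ on a Hopf algebra deforms its product to $a\cdot b=\sigma(a_{1},b_{1})a_{2}b_{2}\sigma^{-1}(a_{3},b_{3})$, and leaves its coproduct unchanged \cite{D}.

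\begin{theorem}\label{5.2}
Let $A$ be a finite-dimensional Hopf algebra over an algebraically closed field of characteristic zero, whose coradical $H$ is a Hopf subalgebra.
Write $\gr A=R\#H$ and $V=R(1)$.
Then $R=\gB(V)$, and there is a $2$-cocycle $\sigma$ such that
\[ A\simeq(\gB(V)\#H)^{\sigma}. \]
In particular, $A$ is generated by the term $A_{1}$ of its coradical filtration.
\end{theorem}
\begin{proof}
$A$ is defined over a countable algebraically closed subfield, which embeds in $\C$.
The existence of $\sigma$ and of the isomorphism amounts to solving a system of polynomial equations.
So we may work over $\C$.
By the Larson-Radford theorem $H$ is semisimple, and the finite-dimensional objects of $\YD$ form a braided fusion category.
Proposition \ref{5.1} (1), applied to $R^{*}$, gives $R=\gB(V)$.

By (\ref{eq5.1}), the third Hochschild cohomology of $R$ in $\YD$ with trivial coefficients vanishes.
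Under this assumption, \cite[Theorem 5.6]{AAM} states that a gauge transformation turns $A$ into $R'\#H$, where $R'$ is a connected bialgebra in $\YD$ with $\gr R'\simeq R$.
Both $A$ and $R'\#H$ have trivial associator, so the gauge transformation is a $2$-cocycle.
By Proposition \ref{5.1} (2), $R'\simeq\gB(V)$.
\end{proof}

Masuoka \cite{M1} proposed that there are finitely many Hopf algebras of each dimension, up to cocycle deformation.
This fails in general \cite{EG}, but holds in our class.

\begin{corollary}\label{5.3}
Over an algebraically closed field of characteristic zero, the Hopf algebras of a given finite dimension with the dual Chevalley property fall into finitely many classes under cocycle deformation.
\end{corollary}
\begin{proof}
There are finitely many semisimple $H$ of bounded dimension \cite{St}.
For each, there are finitely many $V\in\YD$ of bounded dimension.
\end{proof}

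A finite tensor category $\cT$ has the {\em Chevalley property} if its semisimple objects form a tensor subcategory $\cD$.
Pointed finite tensor categories are examples.

\begin{theorem}\label{5.4}
Let $\cT$ be a finite tensor category over $\C$ with the Chevalley property.
There is a finite Nichols algebra $\gB(V)$ in the center $Z(\cD)$ such that $\cT$ is tensor equivalent to the category of $\gB(V)$-comodules in $\cD$.
In particular, $\cT$ is tensor generated by its objects of length at most $2$.
\end{theorem}
\begin{proof}
Put $\cC=Z(\cD)$.
For a coalgebra $Q$ in $\cC$, let $\cD^{Q}$ be the $\cD$-bimodule category of $Q$-comodules in $\cD$.
The Morita equivalence between $\cD\boxtimes\cD^{\mathrm{op}}$ and $\cC$ \cite[Section 5.1]{ENO2}, with the description of finite module categories and their tensor products in \cite{DSS}, gives the following.
Every finite $\cD$-bimodule category is some $\cD^{Q}$.
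The category of left exact bimodule functors $\cD^{Q}\to\cD^{Q'}$ is that of $(Q,Q')$-bicomodules in $\cC$.
Finally, $\cD^{Q}\boxtimes_{\cD}\cD^{Q'}=\cD^{Q\otimes Q'}$.

Write $\cT=\cD^{Q}$.
The inclusion $\cD\to\cT$ corresponds to a simple $Q$-comodule in $\cC$, which freely generates the semisimple comodules over $\cC$.
Replacing $Q$ by the internal coendomorphism coalgebra of its injective hull, we may suppose that $Q$ is connected.
The tensor product of $\cT$ induces a bimodule functor $\cD^{Q\otimes Q}\to\cD^{Q}$, which is the identity on $\cD$, and is exact since $\cD$ is separable.
The corresponding bicomodule is therefore injective over $Q\otimes Q$ with socle $\one$, so it is isomorphic to $Q\otimes Q$.
Thus the functor is corestriction along a coalgebra map $m:Q\otimes Q\to Q$.
Likewise, the associator of $\cT$ is given by a convolution-invertible $\omega:Q^{\otimes3}\to\one$.
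After normalizing the units, $(Q,m,\omega)$ is a coquasi-bialgebra in $\cC$ whose tensor category of comodules in $\cD$ is $\cT$.

We remove $\omega$ by the method of \cite{AAM}.
On the coradical, $\omega$ equals the counit $\varepsilon$.
So $B=\gr Q$ is an associative bialgebra, and it is a Nichols algebra by Proposition \ref{5.1}.
Suppose that $\omega-\varepsilon$ vanishes on the $(n-1)$th term of the coradical filtration of $Q^{\otimes3}$, where $n\geq1$.
It induces $\omega_{n}:B^{\otimes3}(n)\to\one$, which is a normalized Hochschild cocycle by the pentagon identity.
By (\ref{eq5.1}), $\omega_{n}$ is the coboundary of a normalized $\nu:B^{\otimes2}(n)\to\one$.
Lift $\nu$ to a normalized map $Q^{\otimes2}\to\one$ which vanishes on the $(n-1)$th term of the filtration.
The gauge transformation $\varepsilon\pm\nu$, with the appropriate sign, raises $n$, and changes neither $\gr Q$ nor the tensor category of comodules.
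After finitely many steps $\omega=\varepsilon$.
Then $Q$ is a connected bialgebra, and $Q\simeq\gB(V)$ by Proposition \ref{5.1} (2).

Every comodule embeds in $X\otimes\gB(V)$ for some $X\in\cD$.
The comodule $\gB(V)$ is a quotient of a tensor power of its subcomodule $\one\oplus V$.
The latter is a sum of subcomodules of length at most $2$.
This proves the last statement.
\end{proof}

\section{How our results compare with the familiar examples}

\begin{example}\label{6.1}
Let $q$ be a root of unity of order $\ell>1$, and let $B=\C[x]/(x^{\ell})$ be the quantum line in $\Z/\ell$-graded spaces.
Then $\Tor_{i}^{B}(\one,\one)$ is $\one$ for even $i$, and $\C x$ for odd $i$.
Theorem \ref{4.7} says that these two objects differ, which is the condition $q\neq1$.
For $q=1$ the Nichols algebra $\C[x]$ is infinite, and $\Tor_{0}\simeq\Tor_{1}$.
So finiteness cannot be dropped from Theorem \ref{4.7}.
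Nor can characteristic zero be dropped from Proposition \ref{5.1}: over a field $k$ of characteristic $p$, $k[x]/(x^{p^{2}})$ is a finite pre-Nichols algebra in which $x^{p}$ is primitive.
\end{example}

\begin{example}\label{6.2}
For the Hopf algebras $u(\cD,\lambda,\mu)$ of \cite{AS2}, which include the small quantum groups, Theorem \ref{5.2} recovers Masuoka's theorem \cite{M2} that they are cocycle deformations of $u(\cD,0,0)$.
The linking parameters $\lambda$, treated in \cite{M3}, and the root vector parameters $\mu$ no longer need separate arguments.
The theorem applies equally when $H$ is the function algebra of a finite group, an abelian extension, or any other semisimple Hopf algebra.
\end{example}

\begin{remark}\label{6.3}
Our results do not say which $V\in\YD$ have a finite-dimensional Nichols algebra, and they give no formula for $\sigma$.
They show that these are the only two problems left in the lifting method over a given $H$.
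\end{remark}

\end{document}
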